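\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem*{ulemma}{Lemma}
\newtheorem*{utheorem}{Theorem}
\numberwithin{equation}{subsection}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\one}{\mathbf{1}}

\title{Uniform Models for Hyperbolic 3-Manifolds\\ of Bounded Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Away from boundedly many balls, the thick part of a closed hyperbolic 3-manifold of bounded Heegaard genus is shown to be almost isometric to that of boundedly many quasi-Fuchsian convex cores, which can be selected using the topology alone. This gives uniform biLipschitz models for closed manifolds and for convex cores with compressible boundary, with no hypothesis on the injectivity radius or the gluing.
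\end{abstract}

\section{Introduction}\label{1}

Mostow showed that a closed hyperbolic 3-manifold is determined by its topology, but his theorem does not say what the manifold looks like. The proofs of the Ending Laminations Theorem, by Minsky and Brock-Canary-Minsky \cite{Min}, \cite{BCM} and by Rees \cite{R}, do give such a description in infinite volume. They attach an explicit \emph{model manifold} to the end invariants, and show that it is biLipschitz to the hyperbolic manifold. For the quasi-Fuchsian manifold $Q(X,Y)$ with conformal boundary $X\sqcup Y$, the model is built from a hierarchy of curves in \cite{Min}, and from the Teichm\"uller geodesic $[X,Y]$ in \cite{R}, where the equivalence is a coarse one. The constant depends only on the genus.

This uniformity is lost when there are compressing discs. For a handlebody, the constant in Theorem 1.3 of \cite{R} depends on the end invariant. For a closed manifold, presented as a union of two handlebodies, the construction gives nothing. The problem of finding models with constants depending only on the Heegaard genus is discussed in \cite{Sou} and \cite{BMNS}. It is the subject of this paper.

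Throughout, $N$ is a complete oriented hyperbolic 3-manifold with nonabelian fundamental group and compact convex core $C(N)$. It may be closed, in which case $C(N)=N$. The \emph{genus} of $N$ is the Heegaard genus of the compact manifold $\overline N$ with interior $N$. We write $Q$ for a finite, possibly empty, disjoint union of quasi-Fuchsian manifolds, and $C(Q)$ for the union of their convex cores.

An \emph{$(\varepsilon,K)$-match} of $Q$ with $N$ is a diffeomorphism $\Phi:G'\to G$, between open subsets of $C(Q)$ and $C(N)$, with the following properties.
\begin{description}
\item[.] $\Phi$ and $\Phi^{-1}$ multiply lengths of paths by at most $1+\varepsilon$.
\item[.] For some set $E\subset N$ of at most $K$ points, $G$ contains every point of $C(N)$ which has injectivity radius $\geq\varepsilon$ and is at distance $>1$ from $E\cup\partial C(N)$. The same holds for $G'$, and some set $E'\subset Q$ of at most $K$ points.
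\end{description}

\begin{theorem}\label{1.1}
For each $g$ there is $K_0$ with the following property. If $N$ has genus $\leq g$, then there is a union $Q$ of at most $K_0$ quasi-Fuchsian manifolds, over closed surfaces of genus $\leq g$, such that the following hold.
\begin{description}
\item[1.] $|\vol C(N)-\vol C(Q)|\leq K_0$.
\item[2.] For every $\varepsilon>0$ there is an $(\varepsilon,K)$-match of $Q$ with $N$, where $K$ depends only on $g$ and $\varepsilon$.
\item[3.] Let $\mathcal M$ be the union of the model manifolds of the components of $C(Q)$. There is a locally $K_0$-biLipschitz homeomorphism between open subsets of $\mathcal M$ and $C(N)$. For some set $E$ of at most $K_0$ points, the part of $C(N)$ which is omitted lies in the union of the $K_0$-neighbourhood of $E\cup\partial C(N)$ and the Margulis tubes meeting this neighbourhood. The same is true of the part of $\mathcal M$ which is omitted.
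\end{description}
\end{theorem}

So a closed hyperbolic manifold of genus $g$ consists of boundedly many interval bundle models, boundedly many balls of bounded radius, and boundedly many further Margulis tubes. The Dehn fillings of a fixed cusped manifold show that an exceptional set is needed.

For closed $N$, the manifold $Q$ can be chosen without knowing the metric. A triangulation $\tau$ of a closed oriented surface $F$ of genus $\geq2$ determines a point $X_\tau$ of Teichm\"uller space, by making all the triangles equilateral. A \emph{marked product} is $F\times[0,1]$ with triangulations $\tau$, $\tau'$ of its two ends, and we associate $Q(X_\tau,X_{\tau'})$ with it. An \emph{$n$-presentation} of $N$ consists of:
\begin{description}
\item[.] a compact oriented 3-manifold $W$, triangulated with at most $n$ tetrahedra;
\item[.] marked products, all of whose ends are glued simplicially to components of $\partial W$, the remaining components of $\partial W$ being tori;
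\item[.] a degree one map to $N$ from a closed Dehn filling of the resulting manifold.
\end{description}
The manifolds here need not be connected. The \emph{volume} of the presentation is $\vol C(Q)$, where $Q$ is the union of the manifolds associated with the marked products. Let $v_n(N)$ be the infimum of the volumes of all $n$-presentations. This is a topological invariant.

\begin{theorem}\label{1.2}
For each $g$ there is $n_0$ such that the following holds for $n\geq n_0$ and all closed $N$ of genus $\leq g$. The difference $|\vol N-v_n(N)|$ is bounded in terms of $n$. If $Q$ comes from any $n$-presentation of volume $\leq v_n(N)+D$, then conclusions 1 to 3 of \ref{1.1} hold for $Q$, with constants depending on $n$ and $D$ in place of $g$.
\end{theorem}

The closest earlier result is that of Biringer and Souto \cite{BS}. They decompose convex cores into bounded blocks and product regions, assuming only a bound on the rank of the fundamental group, but also assuming a lower bound on the injectivity radius. Namazi \cite{Nam} and Brock-Minsky-Namazi-Souto \cite{BMNS} construct uniform models for gluings with bounded combinatorics and large height. Feller, Sisto and Viaggi \cite{FSV} do so for random Heegaard splittings. No hypothesis of these kinds appears in \ref{1.1}. Brock and Souto announced that the volume of a strongly irreducible splitting is comparable to a distance in the pants graph (see \cite{Sou}). The estimate in \ref{1.2} has only an additive error. With \cite{Br}, it shows that $\vol N$ is coarsely comparable to the least sum of pants distances in an $n$-presentation.

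There are some limitations. The constants are not explicit. Theorem \ref{1.2} finds $Q$ by a minimisation, and not by a formula in a Heegaard diagram. Manifolds with cusps or degenerate ends are not treated.

Both theorems come from a statement about volume. If $f$ maps a compact oriented 3-manifold to $N$, let $\deg f$ be its local degree, a function defined off the image of the boundary. A \emph{system} in $N$ is a map $f$ to $N$ from a finite disjoint union of marked products, which takes each boundary triangle to a geodesic triangle. Its \emph{size} is the number of these triangles. Its \emph{error} is
$$\int_N|\deg f-\one_{C(N)}|.$$
Its \emph{excess} is $\vol C(Q)-\vol C(N)$, where $Q$ is associated with the marked products as before. There is no assumption that $f$ is injective on fundamental groups.

\begin{theorem}\label{1.3}\leavevmode
\begin{description}
\item[1.] If $N$ has genus $\leq g$, then it has a system, with surfaces of genus $\leq g$, whose size, error and excess are bounded above in terms of $g$.
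\item[2.] The excess of any system is bounded below in terms of its size and error.
\item[3.] If a system has size, error and excess at most $D$, then for every $\varepsilon>0$ there is an $(\varepsilon,K)$-match of $Q$ with $N$, where $K$ depends only on $D$ and $\varepsilon$.
\end{description}
\end{theorem}

The proof has three stages.

1. Up to bounded volume, $C(N)$ is filled by boundedly many topological products whose boundaries have bounded combinatorial complexity.

2. Each of these has at least the volume of the corresponding quasi-Fuchsian core, up to an additive constant.

3. There is a map from $C(Q)$ to $N$ with Jacobian essentially at most $1$. By the second stage it loses only a bounded amount of volume, and this forces it to be nearly an isometry.

The first stage begins with minimal surface arguments like those of Lackenby \cite{La}, Colding-Gabai-Ketover \cite{CGK} and Liokumovich-Maximo \cite{LM}. The idea of bounding volume by applying Perelman's work to a double is due to Agol, Storm and Thurston \cite{AST}. The map in the third stage is a relative version of the barycentre map of Besson, Courtois and Gallot \cite{BCG}. Its behaviour at points of nearly maximal Jacobian has been used for stability theorems in \cite{BBCG} and \cite{Song}, in which the volume defect tends to zero. Here the defect is only bounded, and the manifolds are arbitrarily large. The Model Theorem for quasi-Fuchsian manifolds is used once, for 3 of \ref{1.1}.

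The sections are arranged as follows.
\begin{description}
\item[Section 2.] Thick parts and volumes.
\item[Section 3.] Products swept out by surfaces of bounded area.
\item[Section 4.] Products in normal position.
\item[Section 5.] Volume bounds.
\item[Section 6.] BiLipschitz bounds.
\item[Section 7.] Proofs of Theorems \ref{1.1}, \ref{1.2}, \ref{1.3}.
\end{description}
Section \ref{6} can be read independently of Sections \ref{3} to \ref{5}.

\section{Thick parts and volumes.}\label{2}

\subsection{Conventions.}\label{2.1}

In Sections \ref{3} to \ref{5}, the word ``bounded'', the letter $C$ and the symbol $O(1)$ refer to constants depending only on $g$.

A \emph{compression body} $B$ is made from $\partial_+B\times[0,1]$, with $\partial_+B$ connected, by attaching 2-handles on one side and filling in spheres. The rest of its boundary is $\partial_-B$. Handlebodies and products are included. We write $|Du|$ for the total variation of a function $u$. If $f$ is Lipschitz on the boundary of its domain, then $|D\deg f|$ is at most the area of $f$ restricted to the boundary.

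\subsection{Cells.}\label{2.2}

Fix $\mu>0$ so small that the components of $\{\inj\leq\mu\}$ are Margulis tubes at mutual distance $\geq2$. By a \emph{tube} we mean one of these components which has radius $\geq2$. Let $N_0$ be the complement of the interiors of the tubes. It is connected and has universally bounded geometry. We fix a smooth triangulation of $N_0$ whose simplices have universally bounded geometry, and are small compared with the injectivity radius (compare 5.11 of \cite{T}). The \emph{cells} of $N$ are the tetrahedra and the tubes.

If $N_0$ has a bounded number of tetrahedra, then $N$ has bounded volume, and the empty system proves 1 of \ref{1.3}. So in Sections \ref{4} and \ref{5} we assume that $N_0$ has more tetrahedra than any of the bounded collections which occur.

\subsection{Isoperimetric inequalities.}\label{2.3}

\begin{ulemma}
Let $u$ be compactly supported and of bounded variation.
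\begin{description}
\item[1.] On $H^3$, or its quotient by a loxodromic, $\int|u|\leq\frac12|Du|$.
\item[2.] Let $N_0'\neq\emptyset$ be obtained from $N_0$ by removing at most $n$ tetrahedra. Then, on $N$,
$$\int_N|u|\leq C(n)\Big(\int_{N_0'}|u|+|Du|\Big).$$
\end{description}
\end{ulemma}

\begin{proof}
The unit vector field pointing away from a geodesic has divergence $\coth r+\tanh r\geq2$. This gives 1. It also bounds the integral of $|u|$ over a tube by the variation in the tube and the integral over its boundary. By the trace inequality we obtain 2 for $N_0'=N_0$. Each removed tetrahedron is joined to one in $N_0'$ by a chain of at most $n$ steps across faces. Applying the Poincar\'e inequality at each step gives 2 in general.
\end{proof}

\subsection{Simplicial volume and scalar curvature.}\label{2.4}

For a compact orientable 3-manifold $Z$ with empty or toral boundary, or for its interior, let $\Vol Z$ be the simplicial volume, normalised to agree with hyperbolic volume. It is additive for connected sums, subadditive for gluing along tori, and zero for Seifert manifolds \cite{Gr}, \cite{T}.

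Suppose that $Z$ has a complete Riemannian metric in which every end is a rank two hyperbolic cusp. Let $s_-$ be the negative part of the scalar curvature. Then
\begin{equation}\label{2.4.1}
\Vol Z\leq\int_Z(s_-/6)^{3/2}.
\end{equation}
For closed $Z$ with $\Vol Z>0$, it is a consequence of Perelman's work that the Yamabe invariant is $-6(\Vol Z)^{2/3}$; see Section 93 of \cite{KL}, and \cite{AIL}. By H\"older's inequality, the Yamabe constant of any metric is at least $-\|s_-\|_{3/2}$. This gives (\ref{2.4.1}). If there are cusps, fill them along longer and longer slopes, using solid tori whose curvatures tend to $-1$. Both sides of (\ref{2.4.1}) then converge to their values for $Z$.

\subsection{Volumes of quasi-Fuchsian cores.}\label{2.5}

For pants decompositions $P$, $P'$ of $F$, place $P$ and $P'$ in two different fibres of $F\times S^1$, and put
$$v(P,P')=\tfrac12\Vol\big((F\times S^1)\setminus(P\cup P')\big).$$

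\begin{ulemma}
Let $\tau$, $\tau'$ have at most $n$ triangles, and let $P$, $P'$ have hyperbolic length at most $n$ on $X_\tau$, $X_{\tau'}$ respectively. Then
$$\vol C(Q(X_\tau,X_{\tau'}))\leq v(P,P')+C(n).$$
\end{ulemma}

\begin{proof}
First suppose that $P$ and $P'$ have no common curve. Then $v(P,P')$ is the volume of the convex core of the Kleinian surface group with $P$ parabolic at one end and $P'$ at the other, because that core has totally geodesic boundary. This group is a strong limit of groups $Q(X_i,Y_i)$ in which $P$ and $P'$ are pinched \cite{Ab}, and the volumes of the cores converge \cite{Tay}. The Weil-Petersson distances from $X_i$ to $X_\tau$, and from $Y_i$ to $X_{\tau'}$, are bounded \cite{Wo}. The volume of the core is within a bounded amount of the renormalised volume, which is Lipschitz for the Weil-Petersson metric \cite{Sch}. The lemma follows in this case.

In general, $v(P,P')$ is the sum of the corresponding volumes over the subsurfaces cut out by the common curves. Gluing these cores along thrice-punctured spheres \cite{Ad}, we see that the complement in $F\times S^1$ of $P$, $P'$, $P''$, $P'$, placed in four successive fibres, has simplicial volume $2v(P,P')+2v(P',P'')$. Filling in both copies of $P'$ gives
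$$v(P,P'')\leq v(P,P')+v(P',P'').$$
There are finitely many pairs $(\tau',P')$ up to homeomorphism. For each, fix a family of $|P'|+1$ pants decompositions of which no two share a curve. One of these, $P''$, shares no curve with $P$. Its length on $X_{\tau'}$, and $v(P',P'')$, are bounded in terms of $n$. Now apply the first case to $P$ and $P''$.
\end{proof}

\section{Products swept out by surfaces of bounded area.}\label{3}

If $N$ is closed, put $M=N$. Otherwise, let $M$ be a smooth strictly convex compact neighbourhood of $C(N)$, with $\vol(M\setminus C(N))\leq1$ and $\partial M$ of bounded area. This exists because $\partial C(N)$ is intrinsically hyperbolic.

\subsection{The statement.}\label{3.1}

\begin{utheorem}
There are boundedly many disjoint embedded products $\Pi\subset M$, whose union has complement of bounded volume in $M$. Each has the form $\Pi=S\times[0,k]$, with $S$ closed, connected and of genus $\leq g$, and the following hold.
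\begin{description}
\item[1.] For integers $i$, the surfaces $S_i=S\times\{i\}$ have bounded area, and the slabs $R_i=S\times[i-1,i]$ have bounded volume.
\item[2.] The closure of $\overline N\setminus\Pi$ has a decomposition into boundedly many handles.
\end{description}
\end{utheorem}

There is no bound on $k$. We prove this in \ref{3.5}.

\subsection{Minimal surfaces.}\label{3.2}

For this section only, perturb the metric on $M$ so that no closed immersed minimal surface has a nonzero Jacobi field \cite{Wh}. We keep the curvature $\leq-\frac12$ and the boundary convex, and change lengths by a factor of at most $2$. By Gauss-Bonnet, a closed minimal surface $\Gamma$ has $\chi(\Gamma)<0$ and area at most $4\pi|\chi(\Gamma)|$. There are only finitely many embedded ones of genus $\leq g$. For otherwise a sequence of them converges with finite multiplicity, and gives a Jacobi field on the limit or on its double cover. We use three known results.

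\begin{description}
\item[A. Least area surfaces] \cite{MSY}, \cite{FHS}. In a compact irreducible manifold with mean convex boundary, disjoint two-sided incompressible surfaces have least area representatives. Each is an isotopic embedded surface, or double covers a one-sided embedded surface. Their images are disjoint or equal.

\item[B. Min-max] \cite{Ke}, \cite{KLS}. Let $P$ be compact, with empty or strictly stable minimal boundary. Let $H$ be a Heegaard surface, dividing $\partial P$ into $\partial_0P$ and $\partial_1P$. Then there are disjoint embedded minimal surfaces $\Gamma_j\subset P$, and integers $n_j>0$, with
\begin{equation}\label{3.2.1}
\sum n_j\area\Gamma_j>\max(\area\partial_0P,\area\partial_1P).
\end{equation}
Some surface obtained from $H$ by isotopy and surgeries has among its components $n_j$ parallel copies of each two-sided $\Gamma_j$, and $n_j/2$ copies of the boundary of a neighbourhood of each one-sided $\Gamma_j$.

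\item[C. Mean curvature flow with surgery] \cite{BH}, \cite{HK}. A strictly mean convex compact domain in a closed 3-manifold evolves through nested mean convex domains, with nonincreasing boundary area. The evolution is smooth except at finitely many times, when the domain is cut along discs, and some balls and solid tori are discarded. Either the domain disappears, or its boundary converges smoothly, with multiplicity at most two, to a stable minimal surface.
\end{description}

By 1 of \ref{2.3}, the volume lost at each surgery time is bounded, and so is the total volume of the components which are balls at any one time. We discard balls as soon as they appear.

\subsection{Compression bodies.}\label{3.3}

\begin{ulemma}
Let $B$ be a compression body of genus $\leq g$ with minimal boundary, whose interior is embedded in $M$. Then $B$ can be cut, along finitely many surfaces of bounded area, into compression bodies of bounded volume. At most $2g$ of these are not products.
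\end{ulemma}

\begin{proof}
Call a surface in the interior of $B$ \emph{admissible} if it is isotopic to a nonspherical component of a compression of $\partial_+B$. Such a surface cuts $B$ into two compression bodies. Cut repeatedly along admissible minimal surfaces. This process stops, by the finiteness in \ref{3.2}. Let $B'$ be one of the final pieces. It contains no closed one-sided surface.

Some component of $\partial B'$ is unstable. For otherwise we can apply B, with $H$ parallel to $\partial_+B'$. There is no admissible minimal surface, so all the $\Gamma_j$ lie in $\partial B'$. But surgery on $H$ can only give a single copy of $\partial_+B'$, or at most one copy of each component of $\partial_-B'$. This contradicts (\ref{3.2.1}).

If $B'$ is not a product, then $\partial_-B'$ is stable, because A applied to an unstable component would give an admissible minimal surface. So in all cases we can assume that $\partial_+B'$ is unstable. Push it slightly into $B'$, to make it strictly mean convex, and apply C. To do this, we fill in $\partial_-B'$ and extend the metric arbitrarily. The surface $\partial_-B'$ is a barrier to the flow. Each component of the limit is admissible or lies in $\partial_-B'$, and the first is excluded. So the flow sweeps out $B'$. We cut along its surfaces at finitely many suitable times.

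The pieces of $B$ form a rooted tree. For each piece, the genus of $\partial_+$ is at least the sum of the genera of the components of $\partial_-$. If the piece is not a product, then either this inequality is strict, or $\partial_-$ is disconnected. Each of these happens at most $g$ times.
\end{proof}

\subsection{Strongly irreducible splittings.}\label{3.4}

\begin{ulemma}
Let $P$ have empty or minimal boundary, and interior embedded in $M$. Suppose that $P$ has a strongly irreducible Heegaard surface $H$ of genus $\leq g$. Then $P$ can be cut along minimal surfaces, possibly one-sided, into boundedly many compression bodies of genus $\leq g$.
\end{ulemma}

\begin{proof}
Consider the submanifolds $P'$ obtained from $P$ by removing disjoint compression bodies with minimal boundary, such that $H$ is isotopic to a strongly irreducible Heegaard surface of $P'$. There are finitely many, including $P$ itself. Take one of least volume. It has at most $2g$ boundary components. So it is enough to show that $P'$ is a compression body, or is cut into compression bodies by one minimal surface. Suppose that this is false.

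By \cite{CG}, $\partial P'$ is incompressible. Suppose that a component is unstable, and apply A to it. The result is not another boundary component, since $P'$ is not a product. It is not one-sided, since cutting along it would leave a product. It is not a two-sided interior surface, by the choice of $P'$. So $\partial P'$ is strictly stable, and we can apply B.

A strongly irreducible surface which has been compressed on one side cannot then be compressed on the other \cite{CG}. So the components described in B bound disjoint compression bodies, all on one side of $H$. If some $\Gamma_j$ is one-sided, or is isotopic to $H$, then it cuts $P'$ into compression bodies, contrary to our supposition. Any other interior $\Gamma_j$ bounds a compression body which could be removed from $P'$, contrary to the choice of $P'$.

So every $\Gamma_j$ is a boundary component. Since $P'$ is not a compression body, the compression body bounded by a parallel copy of $\Gamma_j$ is a collar. These collars are disjoint, and are on one side of $H$. So all $n_j=1$, and the $\Gamma_j$ all lie in $\partial_0P'$ or all lie in $\partial_1P'$. This contradicts (\ref{3.2.1}).
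\end{proof}

\subsection{Proof of \ref{3.1}.}\label{3.5}

If $\partial M\neq\emptyset$, apply C to $M$. As in \ref{3.3}, the region swept out can be cut along surfaces of bounded area into compression bodies of bounded volume, boundedly many of which are not products. Boundedly many components survive. Each is either an interval bundle whose volume tends to $0$, which we keep as one piece, or converges to a manifold $M_1$ with minimal boundary. Since $M_1$ is obtained from $M$ by cutting along discs, it has genus $\leq g$ \cite{CG}. If $M$ is closed, put $M_1=M$.

By \cite{ST}, boundedly many incompressible surfaces cut $M_1$ into compression bodies and pieces with strongly irreducible splittings, all of genus $\leq g$. Replace these surfaces by least area ones, using A. The only effect on the pieces is that some interval bundles may collapse. Now apply \ref{3.4}, and then \ref{3.3}.

In each of the boundedly many compression bodies, take the maximal stacks of consecutive product pieces, and drop the first and last piece of each stack. What is left of the stacks are the products $\Pi$. Only boundedly many pieces lie outside them. Finally, $M$ is a union of boundedly many compression bodies and interval bundles of bounded genus, one of which is $\Pi$. This gives 2. \qed

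\section{Products in normal position.}\label{4}

The surfaces $S_i$ may have long thin handles, and may be complicated on a very small scale. We shall remove these features by surgery. Some slabs then cease to be products, but we show that only boundedly many do.

\subsection{Counting handles.}\label{4.1}

Let $R$ be a compact oriented 3-manifold, with each boundary component labelled $+$ or $-$. Let $\widehat R$ be obtained by filling its boundary spheres with balls. For a component $R'\neq S^3$ of $\widehat R$, let $h(R')$ be the least genus of a Heegaard surface which separates the two labels. Put
$$c(R)=\sum_{R'\neq S^3}\Big(2(h(R')-1)-\sum_{F\subset\partial R'}(\operatorname{genus}F-1)\Big),$$
where $F$ runs over the components of $\partial R'$. In a compression body of genus $h\geq1$, the sum of $\operatorname{genus}F-1$ over $\partial_-$ is at most $h-1$, with equality only for a product or a solid torus. So $c(R)\geq0$. If $c(R)=0$, then each component of $\widehat R$ is a product with differently labelled ends, a solid torus, or a closed manifold of genus $\leq1$.

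\begin{ulemma}
Let $\mathcal S$ be a closed cooriented surface in $N$, not necessarily connected. Let $R$ be $\overline N$ cut along $\mathcal S$, labelled using the coorientation, and with fixed labels on $\partial\overline N$. Then surgery on $\mathcal S$ along a disc does not increase $c(R)$.
\end{ulemma}

\begin{proof}
The surgery cuts $R$ along the disc, and attaches a 2-handle on the other side of $\mathcal S$. Write $c=c_1-c_2$, where $c_1$ is the sum of the terms $2(h-1)$. A Heegaard surface remains one when a 2-handle is attached to the boundary, so the attachment does not increase $c_1$.

If the boundary of the disc is inessential in $\mathcal S$, then $c_2$ is unchanged, and the cut is a surgery of $\widehat R$ along a sphere. By Haken's lemma, this does not increase $c_1$.

If it is essential, then $c_2$ decreases by at most $2$. By the additivity of Heegaard genus for cutting along discs \cite{CG}, the cut decreases the sum of the numbers $h-1$ by $1$, provided that a new component $S^3$ is counted as $-1$. So $c_1$ decreases by $2$, unless such a component appears. In that case a torus has been compressed to a sphere. Then $c_2$ is unchanged, and $c_1$ does not increase.
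\end{proof}

\subsection{Normal surfaces.}\label{4.2}

We call a closed surface \emph{normal} if it meets the triangles of $N_0$ in arcs, the tetrahedra in discs, and the tubes in discs and incompressible annuli. An arc may have both ends on the same edge. The \emph{weight} is the number of points of intersection with edges.

Any closed two-sided surface in general position can be made normal by surgeries which miss the edges, as in the procedure of Kneser and Haken. First remove circles of intersection with the triangles, innermost ones first. Then compress as far as possible inside each cell. A two-sided incompressible surface in a ball or a solid torus is a union of discs, boundary-parallel annuli and spheres. So the result is normal, apart from spheres contained in single cells, which can be discarded.

A normal surface of bounded weight meets boundedly many cells, and has one of finitely many combinatorial types in the tetrahedra. We isotope it to the following \emph{standard position}. For each tube $T$ which it meets, of radius $\rho$, let $T'$ be the concentric solid torus of radius $\rho-1$.
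\begin{description}
\item[.] Outside the sets $T'$, the surface is smooth, with bounded area, bounded geometry and a collar of definite width. The boundary-parallel discs in $T$ miss $T'$.
\item[.] It meets each flat torus $\partial T'$ radially, in parallel closed geodesics of bounded length.
\item[.] Inside $T'$ it consists either of meridian discs, or of annuli which are unions of fibres of a Seifert fibration. These run radially until they are very close to the core.
\end{description}
Radial projection towards the core contracts exponentially, so a surface in standard position has bounded area.

\subsection{A random perturbation.}\label{4.3}

We say that a compact manifold $V$ is \emph{of product type} if, on cutting it along some disjoint spheres and filling all boundary spheres with balls, we obtain products $F\times[0,1]$ with $F$ of genus between $2$ and $g$, together with manifolds which have abelian fundamental group and empty or toral boundary. We call the former \emph{the products of $V$}. Their ends are components of $\partial V$.

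\begin{ulemma}
There are boundedly many submanifolds $V\subset N$ of product type, with boundaries which are normal, of bounded weight and in standard position, such that
$$\int_N\Big|\sum_V\one_V-\one_{C(N)}\Big|\leq C.$$
\end{ulemma}

The different $V$ need not be disjoint.

\begin{proof}
Cover a neighbourhood of $N_0$ by small coordinate balls, of a fixed radius, whose doubles have bounded overlap. In each doubled ball take a compactly supported diffeomorphism which is, near the original ball, translation by a small random vector. Compose these, in boundedly many rounds of disjoint balls. We obtain a random diffeomorphism $\varphi$ of $N$, isotopic to the identity and uniformly biLipschitz. For each $x\in N_0$, the law of $\varphi(x)$ has bounded density. By Fubini's theorem, for any surface $S$,
\begin{equation}\label{4.3.1}
\mathbb E\big(\text{weight of }\varphi^{-1}(S)\big)\leq C\area S.
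\end{equation}
For each vertex $v$, let $B_v$ be an embedded ball of fixed radius containing the tetrahedra at $v$ and all possible values of $\varphi(v)$. For any smooth domain $U$, the Poincar\'e inequality in these balls gives
\begin{equation}\label{4.3.2}
\mathbb E\sum_v\int_{B_v}|\one_U(x)-\one_U(\varphi(v))|\,dx\leq C\area\partial U.
\end{equation}

Fix one of the products $\Pi$ of \ref{3.1}. Perform the surgeries of \ref{4.2} on the union of \emph{all} the surfaces $\varphi^{-1}(S_i)$, keeping the spheres for the moment. Let $R_i(\varphi)$ be the region into which $\varphi^{-1}(R_i)$ is transformed. The choices can be made locally constant, up to isotopy, on a set of $\varphi$ of full measure. Before surgery, each slab has $c=0$, and the complement of $\varphi^{-1}(\Pi)$ has bounded $c$, by 2 of \ref{3.1}. So $\sum_ic(R_i(\varphi))\leq C$, by \ref{4.1}. If $p_i$ is the probability that $c(R_i(\varphi))>0$, it follows that
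$$\sum_{i=1}^kp_i\leq C.$$
So, after omitting boundedly many indices, we can divide $\{1,\dots,k\}$ into boundedly many intervals $I$ with $\sum_{i\in I}p_i\leq\frac14$.

Fix such an $I$, and let $U=\bigcup_{i\in I}R_i$. Its boundary has bounded area. By Markov's inequality, there is a choice of $\varphi$, depending on $I$, for which three things hold: $c(R_i(\varphi))=0$ for all $i\in I$, the weight of $\varphi^{-1}(\partial U)$ is bounded, and the sum in (\ref{4.3.2}) is bounded. Put
$$V=\bigcup_{i\in I}R_i(\varphi).$$
Cut $V$ along the spheres which separate consecutive regions $R_i(\varphi)$, and fill all boundary spheres. By \ref{4.1}, each component is then a chain of products and solid tori, or a closed manifold of genus $\leq1$. So $V$ is of product type. This remains true when we discard the boundary spheres contained in single cells, innermost ones first. Finally, put $\partial V$ in standard position.

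None of these operations crosses a vertex. So $v\in V$ if and only if $\varphi(v)\in U$. Also, $\one_V$ is constant on all but boundedly many tetrahedra. So the integral of $|\one_U-\one_V|$ over $N_0$ is bounded. Both boundaries have bounded area, so by \ref{2.3} the integral over $N$ is bounded too. Now sum over $I$ and $\Pi$. The omitted slabs have bounded total volume.
\end{proof}

\subsection{The system.}\label{4.4}

For each $V$ in \ref{4.3}, triangulate $\partial V$ with boundedly many triangles. We take each triangle to lie in one cell, the curves on the tori $\partial T'$ to be edge paths, and the triangles outside the sets $T'$ to have bounded geometry. There is no other condition inside the $T'$. The products of $V$ are now marked products. Since $\pi_2(N)=0$, the inclusion of $V$ extends over the balls used to form them. We use the same extension for the two copies of each cutting sphere. Let $f_0$ be the resulting map on the union of the products of all the $V$. Let $f$ be obtained from $f_0$ by straightening the boundary triangles, keeping the vertices fixed.

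\begin{ulemma}
The system $f$ has bounded size and bounded error. The integral of $|\deg f_0-\one_{C(N)}|$ is also bounded.
\end{ulemma}

\begin{proof}
The function $\sum_V\one_V-\deg f_0$ is a signed sum of degree functions. They belong to the balls filling the spheres in the $\partial V$, and to the components with abelian fundamental group. Each of these maps lifts to $H^3$ or to its quotient by a loxodromic. Their boundaries have bounded total area. So the second statement follows from 1 of \ref{2.3}, and \ref{4.3}.

The tubes are convex, so the track of the straightening homotopy meets only boundedly many tetrahedra. On the other tetrahedra, $\deg f=\deg f_0$. A geodesic triangle has area less than $\pi$, so $\deg f-\deg f_0$ has bounded variation. By 2 of \ref{2.3}, it has bounded $L^1$ norm.
\end{proof}

\section{Volume bounds.}\label{5}

We now show that the system of \ref{4.4} has excess bounded above. Fix one of the manifolds $V$.

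\subsection{Pants decompositions.}\label{5.1}

Let $F$ be an end of a product of $V$. Take the cores of the annuli $F\cap T'$ which are essential in $F$, keeping one from each isotopy class. Extend this multicurve to a pants decomposition $P_F$, using curves which miss all the $T'$. Only finitely many triangulated surfaces occur, so we can choose these curves to cross a bounded number of triangles, counted with multiplicity. Each core is parallel to an edge path of bounded length. So $P_F$ has bounded length on $X_\tau$, where $\tau$ is the triangulation of $F$.

Let $L$ be the union of all the $P_F$. We regard it as a link in the double $DV$. Then $DV\setminus L$ is a disjoint union of connected sums. The summands are manifolds $(F\times S^1)\setminus(P\cup P')$, one for each product of $V$, and manifolds of zero simplicial volume. Let $Q_V$ be associated with the products of $V$. By \ref{2.5},
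\begin{equation}\label{5.1.1}
\vol C(Q_V)\leq\tfrac12\Vol(DV\setminus L)+C.
\end{equation}

\subsection{A metric on the double.}\label{5.2}

\begin{ulemma}
$\Vol(DV\setminus L)\leq2\vol V+C$.
\end{ulemma}

\begin{proof}
Let $T$ be one of the boundedly many tubes which meet $\partial V$, with radius $\rho$ and core length $\ell\leq2\mu$. Its metric is
$$dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dz^2.$$
On $T\setminus T'$, interpolate between this and the cusp metric
$$dr^2+\tfrac14e^{2r}(d\theta^2+dz^2),$$
and replace $T'$ by the cusp $-\infty<r\leq\rho-1$. The curvature on $T\setminus T'$ changes by $O(e^{-2\rho})$, and so does the logarithm of the volume form. This region has volume $O(\ell e^{2\rho})$. So the integral of $(s_-/6)^{3/2}$ over any part of it changes by $O(1)$.

Let $Z$ be obtained from $V$ by replacing each $V\cap T'$ by the part of the cusp lying over $V\cap\partial T'$. This part has volume $\frac12\area(V\cap\partial T')+O(1)$. The same is true of $V\cap T'$. For the vector field $\frac12\tanh r\,\partial_r$ has divergence $1$ in the tube, its flux through $\partial V$ is bounded, and $(1-\tanh(\rho-1))\area\partial T'$ is bounded.

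In the cusps, $\partial Z$ lies over flat geodesics, and so is totally geodesic. So the double $DZ$ is smooth and hyperbolic there, with rank two cusps. The rest of $\partial Z$ has bounded area, bounded geometry and a definite collar. We can therefore smooth the metric on $DZ$ by changing it on a set of bounded volume, keeping the curvature bounded.

Let $L'$ consist of the components of $L$ which miss the $T'$. We can take $L'$ to have bounded length, bounded curvature and a tubular neighbourhood of definite radius. Replace this neighbourhood by cusps, joined to the rest by collars of bounded volume and curvature. We now have a complete metric on $DZ\setminus L'$ with
$$\int(s_-/6)^{3/2}\leq2\vol V+C.$$
By (\ref{2.4.1}), this bounds $\Vol(DZ\setminus L')$.

Finally, $DV\setminus L$ is obtained from $DZ\setminus L'$ by truncating some cusps, and gluing in the doubles of the sets $V\cap T'$, with the other components of $L$ removed. If $\partial V$ meets $T'$ in annuli, this double is Seifert fibred, and those components of $L$ are fibres. Otherwise it is a union of solid tori, disjoint from $L$. So $\Vol(DV\setminus L)\leq\Vol(DZ\setminus L')$.
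\end{proof}

\section{BiLipschitz bounds.}\label{6}

In this section $f$ is any system in $N$, and $Q$ is associated with it. In \ref{6.1}, constants depend only on the size of $f$.

\subsection{The barycentre map.}\label{6.1}

Let $Y_1$ and $Y$ be the closed $1$- and $2$-neighbourhoods of $C(Q)$. The nearest point retraction from the conformal boundary to $\partial Y$ is uniformly biLipschitz \cite{EM}, and only finitely many Riemann surfaces $X_\tau$ occur. So we can identify $Y$ with the domain of $f$, in such a way that the triangles of $\partial Y$ are boundedly biLipschitz to a standard triangle. The components of $\partial C(Q)$ have bounded diameter, and $Y\setminus C(Q)$ has bounded volume.

\begin{ulemma}
For each $b\in(2,3)$ there is a Lipschitz map $\Phi:Y\to N$, smooth in the interior of $Y_1$, with $\deg\Phi=\deg f$ almost everywhere. Its Jacobian $J$ satisfies $|J|\leq(b/2)^3$ on $Y_1$, and $|J|\leq C$ on $Y$.
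\end{ulemma}

\begin{proof}
We work on one component, with universal cover $\tilde Y\subset H^3$ and covering group $\Gamma$. Let $\tilde f:\tilde Y\to H^3$ lift $f$, and fix $o\in\tilde Y$. For $x\in\tilde Y$, let $(w_\gamma(x))_{\gamma\in\Gamma}$ be the unit vector in $\ell^2$ proportional to
$$\big((\cosh d(x,\gamma o))^{-b/2}\big)_{\gamma\in\Gamma}.$$
This makes sense because $b>2$. For $x$ in the closure of $\tilde Y\setminus\tilde Y_1$, project $x$ along the normal ray to $\partial\tilde Y$. Let $(t_v(x))$ be the unit vector proportional to the barycentric coordinates of the projection, where $v$ runs over the vertices of $\partial\tilde Y$. Put $\vartheta(x)=\frac\pi2d(x,\tilde Y_1)$. List the functions $w_\gamma\cos\vartheta$ and $t_v\sin\vartheta$ together as $a_j$, so that $\sum a_j^2=1$. Let $p_j$ be the corresponding point $\tilde f(\gamma o)$ or $\tilde f(v)$. Put
$$\sigma_x=\sum_ja_j(x)^2\nu_{p_j},$$
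where $\nu_p$ is the visual probability measure on $\partial H^3$ seen from $p$.

Let $\beta_\xi$ be the Busemann function of $\xi\in\partial H^3$. Define $\tilde\Phi(x)$ to be the unique minimum of the proper strictly convex function $\int\beta_\xi\,d\sigma_x(\xi)$. This is equivariant, so it defines $\Phi$. The regularity follows from the implicit function theorem.

The function $\int\beta_\xi\,d\nu_p(\xi)$ increases with the distance from $p$. So $\tilde\Phi$ maps each simplex of $\partial\tilde Y$ into the convex hull of the images of its vertices. The geodesic homotopy from $f$ to $\Phi$ therefore keeps $\partial Y$ in a set of measure zero. So the degrees agree almost everywhere.

Define quadratic forms at $\tilde\Phi(x)$ and at $x$ by
$$H=\int(d\beta_\xi)^2\,d\sigma_x(\xi),\qquad A=4\sum_j(da_j)^2.$$
Then $H$ is positive definite, with trace $1$. The Hessian of $\beta_\xi$ is $I-(d\beta_\xi)^2$. Differentiating the equation $\int d\beta_\xi\,d\sigma_x=0$, and using the Cauchy-Schwarz inequality, we obtain
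\begin{equation}\label{6.1.1}
|\langle(I-H)\,d\Phi(u),u'\rangle|\leq A(u)^{1/2}H(u')^{1/2}
\end{equation}
for all tangent vectors $u$, $u'$. Hence
\begin{equation}\label{6.1.2}
|J|\leq\frac{(\det H)^{1/2}}{\det(I-H)}\,(\det A)^{1/2}.
\end{equation}
By \cite{BCG}, the first factor is at most $(3/4)^{3/2}$, with equality only if $H=\frac13I$. On $Y_1$ we have $\operatorname{tr}A\leq b^2$, because $|\nabla\log\cosh d|\leq1$, and so $\det A\leq(b^2/3)^3$. Elsewhere $A$ is bounded.
\end{proof}

From now on, we write $\kappa=(b/2)^3$, and take $b$ so close to $2$ that $(\kappa-1)\vol Y\leq1$. If $e$ is the error of $f$, then
\begin{equation}\label{6.1.3}
\vol C(N)-e\leq\int_YJ\leq\int_Y|J|\leq\vol C(Q)+C.
\end{equation}

\subsection{Points where the Jacobian is nearly 1.}\label{6.2}

\begin{ulemma}
Given $\varepsilon>0$, there are $\eta$, $r\in(0,\frac1{20})$, depending only on $\varepsilon$, such that the following hold if $b<2+\eta$ and $x\in C(Q)$.
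\begin{description}
\item[1.] If $J(x)\geq1-\eta$, then $\tilde\Phi$ is a $(1+\varepsilon)$-biLipschitz embedding on the ball of radius $10r$ about a lift of $x$, with universally bounded second derivative.
\item[2.] If $J(x)<1-\eta$, then $J<1-\frac12\eta$ on the ball $B(x,r)$.
\end{description}
\end{ulemma}

\begin{proof}
The first factor in (\ref{6.1.2}) tends to $0$ when $H$ tends to a form of rank two. If two eigenvalues $\lambda$, $\lambda'$ tend to $0$, it is asymptotic to $\sqrt{\lambda\lambda'}/(\lambda+\lambda')$, which is at most $\frac12<(3/4)^{3/2}$. So it is close to its maximum only when $H$ is close to $\frac13I$.

Suppose that $J\geq1-\eta$ at some point within distance $\frac12$ of $C(Q)$, with $\eta$ small. Then both factors in (\ref{6.1.2}) are nearly maximal. So $H$ is close to $\frac13I$, and $A$ is close to $\frac43I$. By (\ref{6.1.1}), $\|d\Phi\|$ is at most slightly more than $1$. Since $J$ is close to $1$, $d\Phi$ is close to an isometry at this point.

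On $\tilde Y_1$, the first two derivatives of $x\mapsto\sigma_x$ are universally bounded in total variation norm. The derivatives of Busemann functions are also universally bounded. So, wherever $H\leq\frac23I$, differentiation of the defining equation gives universal bounds on $d\Phi$, $\nabla H$ and $\nabla d\Phi$. The bound on $\nabla H$ shows that $H\leq\frac23I$ on a ball of universal radius about our point. So $d\Phi$ and $J$ are universally Lipschitz on this ball. Taking $r$ small gives 1. It also gives 2, on applying the Lipschitz bound at any point of $B(x,r)$ where $J\geq1-\frac12\eta$.
\end{proof}

\subsection{Construction of the match.}\label{6.3}

\begin{ulemma}
If the size, error and excess of $f$ are at most $D$, then for $b$ close enough to $2$, a restriction of $\Phi$ is an $(\varepsilon,K)$-match, where $K=K(D,\varepsilon)$.
\end{ulemma}

\begin{proof}
We can assume that $\varepsilon<\frac1{10}$. In this proof, bounds depend on $D$ and $\varepsilon$. Let $m(y)$ be the number of points in $\Phi^{-1}(y)$. By (\ref{6.1.3}) and the area formula, $\int m\leq\vol C(N)+C$. Also, $m\geq1$ on $C(N)$, except on a set of volume $\leq D$. So $\int|m-\one_{C(N)}|$ is bounded. Let $\Omega$ be the set of $y$ with $m(y)\geq2$ or $y\notin C(N)$. On $\Omega$ we have $m\leq2|m-\one_{C(N)}|$. Using (\ref{6.1.3}) again, we obtain
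\begin{equation}\label{6.3.1}
\int_{Y_1}(\kappa-J)+\int_{\Phi^{-1}(\Omega)}|J|\leq C.
\end{equation}
Both integrands are nonnegative.

Take $\eta$ and $r$ from \ref{6.2}, and put $\delta=\frac1{10}\min(r,\varepsilon)$. Call $x\in C(Q)$ \emph{regular} if $\inj(x)\geq\delta$ and $J(x)\geq1-\eta$. Call it \emph{good} if, in addition, $\Phi(x)\in C(N)$ and no other regular point has the same image.

Suppose that $x\in C(Q)$ has $\inj(x)\geq\delta$ and is not good. We claim that $B(x,\delta)$ contributes a definite amount to (\ref{6.3.1}). If $x$ is not regular, this follows from 2 of \ref{6.2}. If $x$ is regular and $\Phi(x)\notin C(N)$, then by convexity a half-ball at $\Phi(x)$ lies in $\Omega$, and the claim follows from 1 of \ref{6.2}. Finally, suppose that $x'\neq x$ is regular, with $\Phi(x')=\Phi(x)$. For $z\in B(x,\delta)$, lift the image of the segment from $x$ to $z$ to a path starting at $x'$. By uniqueness of lifts under a local diffeomorphism, this path does not end at $z$. So $\Phi(B(x,\delta))\subset\Omega$. This proves the claim.

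It follows that there is a set $E'$ of boundedly many points, whose closed $2\delta$-neighbourhood contains all such $x$, and also contains $\partial C(Q)$. Put
$$G'=\{x\in C(Q):\inj(x)>\delta,\ d(x,E')>2\delta\},\qquad G=\Phi(G').$$
The set $G'$ is open and consists of good points. So $\Phi:G'\to G$ is a diffeomorphism, and has the required distortion. It remains to show that $G$ is large.

First note that if $x\in C(Q)$, $J(x)\geq1-\eta$ and $\inj(x)\leq\delta$, then
\begin{equation}\label{6.3.2}
\inj(\Phi(x))<2\delta.
\end{equation}
For two lifts of $x$ at distance $\leq2\delta$ are mapped, by 1 of \ref{6.2}, to two distinct lifts of $\Phi(x)$ at distance $<4\delta$.

Every point of the frontier of $G$ is the image of a point of the frontier of $G'$. Such a point is regular, and either has injectivity radius $\delta$ or is within $2\delta$ of $E'$. So the part of the frontier of $G$ where $\inj\geq2\delta$ is within $5\delta$ of a set $E_1$ of boundedly many points.

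Let $Z$ be the set of $y\in C(N)\setminus G$ with $\inj(y)\geq2\delta$. By (\ref{6.3.2}), a point of $Z$ either has $m(y)=0$, or is in the image of one of three sets: $Y\setminus C(Q)$, the $2\delta$-neighbourhood of $E'$, and the set in $C(Q)$ where $J<1-\eta$. All three have bounded volume, the last by (\ref{6.3.1}). So $Z$ has bounded volume.

Now let $y\in C(N)\setminus G$ have $\inj(y)\geq\varepsilon$, and be at distance $>1$ from $E_1\cup\partial C(N)$. The embedded ball $B(y,\delta)$ misses the frontier of $G$, and so is contained in $Z$. So a maximal $2\delta$-separated set $E_2$ of such points $y$ has boundedly many elements. Take $E=E_1\cup E_2$.
\end{proof}

\subsection{Margulis tubes.}\label{6.4}

\begin{ulemma}
Let $\varepsilon$ be a sufficiently small universal constant. Then the match of \ref{6.3} can be modified so that it extends across all tubes in $C(Q)$ and $C(N)$ which are at distance $>3$ from $E'\cup\partial C(Q)$ and $E\cup\partial C(N)$ respectively. The result is a homeomorphism which is locally biLipschitz, with a universal constant.
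\end{ulemma}

\begin{proof}
Let $T$ be such a tube in $C(Q)$. The argument for a tube in $C(N)$ is the same, using $\Phi^{-1}$. The unit neighbourhood of $\partial T$ is in $G'$, and the $\frac12$-neighbourhood of $\Phi(\partial T)$ is in $G$. A short loop which is null-homotopic is null-homotopic in a small ball. So $\Phi$ changes the injectivity radius near $\partial T$ by a factor of at most $1+\varepsilon$. Thus $\Phi(\partial T)$ is close to the boundary of a Margulis tube $T_1$ of $N$.

By \ref{6.2}, $\tilde\Phi$ is locally $C^1$-close to an isometry. This isometry nearly conjugates a shortest covering transformation at a point of $\partial T$ to one at the image point, and so it nearly preserves the direction towards the axis. So $\Phi(\partial T)$ is an embedded torus which is nearly perpendicular to the radial lines of $T_1$. A small radial adjustment makes $\Phi$ map $\partial T$ onto $\partial T_1$, with small distortion.

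The original map $\Phi$ is defined on all of $T$, so meridians go to meridians. A biLipschitz map between tube boundaries which preserves meridians extends to a uniformly biLipschitz map of the tubes (Section 8 of \cite{BCM}). Use this extension in $T$.
\end{proof}

\section{Proofs of Theorems \ref{1.1}, \ref{1.2}, \ref{1.3}.}\label{7}

\subsection{Proof of \ref{1.3}.}\label{7.1}

The system of \ref{4.4} has bounded size and error. By (\ref{5.1.1}), \ref{5.2} and \ref{4.3},
$$\vol C(Q)\leq\sum_V(\vol V+C)\leq\vol C(N)+C'.$$
This proves 1. Statement 2 is contained in (\ref{6.1.3}), and 3 is \ref{6.3}. \qed

\subsection{Proof of \ref{1.1}.}\label{7.2}

Take the system given by 1 of \ref{1.3}. Then 1 and 2 follow from the rest of \ref{1.3}. For 3, fix $\varepsilon$ as in \ref{6.4}, and so small that every point with $\inj<\varepsilon$ lies in a tube. The Bilipschitz Model Theorem \cite{BCM} gives a homeomorphism from each model manifold onto a neighbourhood of the corresponding convex core, which is biLipschitz with constant depending only on the genus. Compose this with the map of \ref{6.4}. \qed

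\subsection{Proof of \ref{1.2}.}\label{7.3}

Given an $n$-presentation, straighten the map on the tetrahedra of $W$. Its restriction to the marked products is a system $f$ of size $\leq4n$. The function $1-\deg f$ is the sum of the degree functions of the tetrahedra and of the filling solid tori. A geodesic tetrahedron has universally bounded volume, and 1 of \ref{2.3} applies to the solid tori. So the error of $f$ is bounded in terms of $n$. By 2 of \ref{1.3},
$$v_n(N)\geq\vol N-C(n).$$
We shall show that the system of \ref{4.4} can be chosen to come from an $n_0$-presentation, with $n_0$ bounded in terms of $g$. Then $v_n(N)\leq\vol N+C$ for $n\geq n_0$. So any $n$-presentation of volume $\leq v_n(N)+D$ has bounded excess, and the theorem follows as in \ref{7.2}.

Let $\Sigma$ be the union of the ends of the products in \ref{4.4}, mapped to $N$ by $f_0$. Let $\Lambda$ be the union of the cells which meet $f_0(\Sigma)$, or on which $\deg f_0\neq1$. By \ref{4.4}, there are boundedly many such tetrahedra. Each such tube is adjacent to one of them, so $\Lambda$ has boundedly many cells. If $\Lambda=N$, we take $W=N_0$, with no products. Otherwise, the chain $f_0-[N]$ has degree zero outside $\Lambda$, and so $\Sigma$ is null-homologous in $\Lambda$.

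A tube which meets $f_0(\Sigma)$ in a meridian disc has a meridian of bounded length. So it has bounded radius, and we can triangulate it with boundedly many tetrahedra, and cease to regard it as a tube. In the other tubes of $\Lambda$, push the discs and annuli of $\Sigma$ into the boundary tori. Let $\Lambda_1$ be $\Lambda$ with the interiors of these tubes removed. Retriangulate each of the tori with boundedly many triangles, keeping those which are faces of tetrahedra of $\Lambda$. In \ref{4.4} we were free to choose the triangulations of the annuli of $\Sigma$. Choose them now to be pulled back from bounded subdivisions of these tori.

There are then only finitely many possibilities, up to isomorphism, for the complex $\Lambda_1$ with its distinguished tori, the triangulated surface $\Sigma$, and the homotopy class of $\Sigma\to\Lambda_1$. In $H_2(\Lambda_1)$, the class of $\Sigma$ is an integer combination of the classes of the tori. Homology and oriented bordism agree in dimension two. So, for each possibility, we can fix a triangulated oriented 3-manifold $W$ mapping to $\Lambda_1$, whose boundary consists of $-\Sigma$ and copies of the tori. Glue in the products, and fill each copy of a torus with a copy of its tube. The resulting closed manifold maps to $N$. Its degree, computed at a point outside $\Lambda$, is $1$. \qed

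\end{document}
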